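\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\DeclareMathOperator{\riem}{Rm}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zr}{Z_{\mathrm{reg}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Weak--strong uniqueness for Ricci flow]{Weak--strong uniqueness for Ricci flow from singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a compact metric space which is a Riemannian manifold outside a closed set of codimension $d>2$. Suppose that one Ricci flow out of $Z$ is non-negatively curved to leading order as $t\to0$, and that $\limsup tR<(d-2)/2$ along it. We show that every Ricci flow out of $Z$, on any closed manifold, with curvature $O(1/t)$, scalar curvature bounded below and the correct initial volume, coincides with it. The singular set need not be discrete or stratified, and neither flow is assumed to be asymptotically self-similar. The main tool is a new Harnack inequality for a pair of Ricci flows. It bounds the scalar curvature of an arbitrary flow from below in terms of a non-negatively curved one.
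\end{abstract}
\maketitle

\section{Introduction}
A smooth metric on a closed manifold determines a unique solution of the Ricci flow
$$\partial_t g=-2\ric(g),$$
by Hamilton \cite{Ham82}. For singular initial data much more is known about existence than about uniqueness. Gianniotis--Schulze \cite{GS} construct a flow from spaces with isolated, positively curved conical singularities, by inserting the expanding solitons of Deruelle \cite{Der}. Their aim is to restart a flow which has run into a conical singularity, as in the example of Feldman--Ilmanen--Knopf \cite{FIK}. Chen--Hallgren--Lavoyer \cite{CHL} give a K\"ahler counterpart. Bamler--Cabezas-Rivas--Wilking \cite{BCW} start the flow from non-collapsed limits of manifolds with curvature operator bounded below.

To define a flow through singularities one also needs to know that there is no other continuation. This fails for general cones, by Angenent--Knopf \cite{AK}; see also Deruelle--Ozuch--Schulze \cite{DOS}. The known uniqueness theorems in higher dimensions are perturbative, or impose a strong structure on \emph{both} flows. Deruelle \cite{Der} compares two non-negatively curved expanders. Flower \cite{Flo} compares flows with sectional curvature bounded below out of Reifenberg spaces. Flower--Lee--Schulze \cite{FLS} prove that two flows with non-negative sectional curvature and $|\riem|\le C/t$ agree if their initial distances agree, and give a variant under a lower bound on the complex sectional curvature. For stability results see Deruelle--Lamm \cite{DL}, Deruelle--Schulze--Simon \cite{DSS} and Chan--Lavoyer--Lee \cite{CLL}. The flow in \cite{CHL} is unique among K\"ahler flows, and it is pointed out there that the flow of \cite{GS} is not known to be unique.

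A flow emerging from a singularity has no a priori reason to have such a structure, or even to have the expected topology. What it should inherit from its past is a lower bound on the scalar curvature. In this paper we prove a uniqueness theorem in which this is the only sign condition on the second flow. We allow the following initial spaces.

\begin{definition}\label{def:space}
Let $2<d\le n$, with $d$ real. A compact metric space $Z$ has \emph{singularities of codimension $d$} if it is locally isometric to a smooth Riemannian $n$-manifold $(\Zr,g_Z)$ outside a non-empty, closed, nowhere dense set $\Sigma$, and, with $r=\dist_Z(\cdot,\Sigma)$:
\begin{enumerate}
\item $|\nabla^j\riem(g_Z)|\le Cr^{-2-j}$ for $j\le2$, and $\mathrm{inj}(g_Z)\ge r/C$.
\item $\vol B(z,\ell)\le C\ell^n$ and $\vol(B(z,\ell)\cap\{r\le\rho\})\le C\ell^{n-d}\rho^d$ for all $z\in Z$ and $0<\rho\le\ell$.
\end{enumerate}
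Volumes are those of $g_Z$, so that $\Sigma$ has measure zero.
\end{definition}

\begin{definition}\label{def:flow}
A Ricci flow $(M,g(t))_{t\in(0,T]}$ on a closed connected manifold \emph{comes out of $Z$} if $|\riem|\le C/t$ and there is a continuous surjection $\pi:M\to Z$, which is a diffeomorphism over $\Zr$, such that as $t\to0$
$$\pi_*g(t)\to g_Z\ \text{ in }C^\infty_{loc}(\Zr),\qquad \dist_{g(t)}\to\pi^*\dist_Z\ \text{ uniformly}.$$
It is \emph{asymptotically non-negatively curved} if in addition:
\begin{enumerate}
\item[(a)] Its complex sectional curvatures are at least $-o(1/t)$, uniformly as $t\to0$.
\item[(b)] $\vol_{g(t)}B_{g(t)}(x,\sqrt t)\ge t^{n/2}/C$ for all $x$ and $t$.
\item[(c)] For each $\eta>0$ there is $C_\eta$ with $\dist_{g(t)}\le(1+\eta)\pi^*\dist_Z+C_\eta\sqrt t$.
\end{enumerate}
\end{definition}

Conditions (a)--(c) hold for non-collapsed flows with curvature operator bounded below, which is the class produced in \cite{BCW}. They also allow the curvature to be unbounded below, as it may be in \cite{GS}. Our main result is the following.

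\begin{theorem}\label{thm:main}
Let $Z$ have singularities of codimension $d$. Let $(N,h(t))$ be an asymptotically non-negatively curved Ricci flow out of $Z$ with
\begin{equation}\label{threshold}
b:=\limsup_{t\to0}\ t\max_N R_{h(t)}<\frac{d-2}{2}.
\end{equation}
Let $(M,g(t))$ be any Ricci flow out of $Z$ such that
\begin{equation}\label{weak}
R_{g(t)}\ge-C\qquad\text{and}\qquad\lim_{t\to0}\vol(M,g(t))=\vol(Z).
\end{equation}
Then there is a diffeomorphism $\Phi:M\to N$ with $\pi_N\circ\Phi=\pi_M$ and $\Phi^*h(t)=g(t)$ for as long as both flows exist.
\end{theorem}

In particular the topology of $M$, and the asymptotic non-negativity of its curvature, are conclusions. No tangent cones or solitons appear in the statement or in the proof. When the singularities are conical, \eqref{threshold} can be checked on the link, and we obtain the following.

\begin{corollary}\label{cor}
Let $Z$ be a compact $n$-dimensional space with isolated conical singularities, $n\ge3$. Every Ricci flow out of $Z$ satisfying \eqref{weak} coincides with $h(t)$ in each of the following cases.
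\begin{enumerate}
\item The links are spheres with $\riem>1$ and sectional curvatures less than $2-\frac1{n-1}$, and $h(t)$ is the flow of \cite[Theorem 1.1]{GS}.
\item $Z$ is a K\"ahler space as in \cite[Theorem A]{CHL}, the singularities are modelled on the asymptotic cone of the Feldman--Ilmanen--Knopf shrinker on the blow-up of $\mathbb C^m$, $n=2m\ge4$, and $h(t)$ is the K\"ahler--Ricci flow of that theorem.
\end{enumerate}
Moreover, for every closed connected Riemannian manifold $Y$, every Ricci flow out of $Z\times Y$ satisfying \eqref{weak} is the product of $h(t)$ with the flow of $Y$.
\end{corollary}

The shrinker in (2) models every non-collapsed finite time singularity on a compact K\"ahler surface \cite{CCD,CHM}. The competitor in (2) is not assumed to be K\"ahler, and in the last statement it is not assumed to split.

The proof of Theorem \ref{thm:main} rests on a Harnack inequality which has a curvature hypothesis on only one of two flows. We write $\Box=\partial_t-\Delta_{g(t)}$.

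\begin{theorem}\label{thm:harnack}
Let $(N,h(t))_{t\in(0,T]}$ be a closed Ricci flow with non-negative complex sectional curvature, and let $(M,g(t))_{t\in[t_0,T]}$, $t_0>0$, be any closed Ricci flow. Let $\varphi_t:(M,g(t))\to(N,h(t))$ solve the harmonic map heat flow, put $k=\mathrm{Id}-d\varphi\,d\varphi^*$, and let $\chi,\xi$ be smooth solutions of
$$\Box\chi=\la\ric_h,k\ra,\qquad\Box\xi=\tfrac1t\la\ric_h,k\ra .$$
Suppose that at time $t_0$ we have $k>0$ and, for all $v\in TM$,
\begin{equation}\label{harnack}
R_g+|v|^2+2\big(\partial_t\chi+d\chi(v)\big)+\xi\ \ge\ R_h\circ\varphi+|\partial_t\varphi+d\varphi(v)|^2 .
\end{equation}
Then both inequalities hold at all later times.
\end{theorem}

Integrated along a path, \eqref{harnack} says that $\varphi$ decreases the length $\int(R+|\dot\gamma|^2)\,dt$ of Perelman and Lott \cite{Per,Lott}, up to terms which are generated linearly by the defect $k$. It is a nonlinear relative of the linear trace Harnack inequality of Chow--Hamilton \cite{CH}. For flat targets it reduces to the evolution of Perelman's weighted scalar curvature.

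To prove Theorem \ref{thm:main} we map $M$ onto $N$ by a $1$-Lipschitz harmonic map heat flow. That such a bound is preserved goes back to Bamler--Brendle \cite{BB} and Lee--Tam \cite{LT}. It is the basis of \cite{FLS}, from which we also take the ideas of comparing weighted volumes and of smoothing a coarsely Lipschitz map by a heat flow. The map shows that $M$ has at least the volume of $N$. In \cite{FLS} the opposite inequality follows by exchanging the two flows, which is impossible here, and Theorem \ref{thm:harnack} takes the place of this step. Roughly, the excess volume $\mathcal V$ and $\mathcal X=\int\xi$ satisfy
$$\mathcal V'\le bt^{-1}\mathcal V+\mathcal X,\qquad\mathcal X'\le bt^{-2}\mathcal V .$$
Solutions of this system grow at most like $t^{1+b}$, whereas the singular set can only produce an excess of order $t^{d/2}$.

This explains \eqref{threshold}. It is a real restriction of our result, since it excludes very thin cones, and we do not know whether it can be removed. Singularities of codimension two are not covered either.

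{\bf Outline.} Section \ref{sec:prelim} collects standard estimates. In Section \ref{sec:harnack} we prove Theorem \ref{thm:harnack} and derive a weighted volume inequality from it. In Section \ref{sec:unique} we reduce Theorem \ref{thm:main} to two statements: the flows are close at small times, Lemma \ref{lem:close}, and they then remain close, Lemma \ref{lem:stable}. These are proved in Section \ref{sec:proofs}. Corollary \ref{cor} is proved in Section \ref{sec:cones}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flows out of $Z$.}
Let $g(t)$ come out of $Z$. We identify $\pi^{-1}(\Zr)$ with $\Zr$ and write $r$ for $r\circ\pi$. Perelman's pseudolocality theorem and Shi's estimates (see \cite[Corollary A.5]{Top}), applied from times tending to zero, control the curvature for $t\le r^2/C$. Together with $|\riem|\le C/t$ they give
\begin{equation}\label{curv}
|\nabla^j\riem|\le C(t+r^2)^{-1-j/2},\qquad j\le2 .
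\end{equation}
Hence, for each $c>0$, the metrics $g(t)$ and $g_Z$ are uniformly equivalent on $\{r\ge c\sqrt t\}$, and there
\begin{equation}\label{outer}
\sum_{j\le2}r^j\,|(\nabla^{g_Z})^j(g(t)-g_Z)|\le Ct/r^2 .
\end{equation}
By Hamilton's distance distortion estimate \cite[Lemma 8.33]{CLN},
\begin{equation}\label{distortion}
\dist_{g(t)}+C\sqrt t\ \text{ is non-decreasing, so }\ \pi^*\dist_Z\le\dist_{g(t)}+C\sqrt t .
\end{equation}

If \eqref{weak} holds, then $e^{-Ct}dv_{g(t)}$ is non-increasing. Its limit as $t\to0$ equals $dv_Z$ on $\Zr$ and has total mass $\vol(Z)$. Therefore $\pi^{-1}(\Sigma)$ is a null set and
\begin{equation}\label{volume}
\pi_*dv_{g(t)}\le C\,dv_Z .
\end{equation}
Finally, Definition \ref{def:space}(2) gives, for $z\in Z$ and $\rho\le\ell$,
\begin{equation}\label{integrals}
\int_Ze^{-\dist_Z(z,\cdot)/\ell}\,dv_Z\le C\ell^n,\qquad
\int_{\{r\le\rho\}}e^{-\dist_Z(z,\cdot)/\ell}\,dv_Z\le C\ell^{n-d}\rho^d .
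\end{equation}
All of these estimates are invariant under parabolic rescaling.

\subsection{A slowly varying weight.}\label{sub:weight}
By Definition \ref{def:space}(1) there is a smooth function $\bar r$ on $\Zr$, comparable to $r$, with $|\nabla\bar r|+r|\nabla^2\bar r|\le C$. Extend it by zero. Let $\zeta$ be smooth and convex, equal to $1$ on $[0,\frac12]$ and to the identity on $[\frac32,\infty)$. For $\theta\in(0,1)$ define on $N$
$$D=t+\theta t\,\zeta(\bar r^2/t).$$
Since $\zeta(x)-x\zeta'(x)\ge0$, it follows from \eqref{outer} that, with respect to $h(t)$,
\begin{equation}\label{D}
\begin{gathered}
\partial_tD\ge1,\qquad|\nabla D|^2\le C\theta D,\qquad|\nabla^2D|\le C\theta,\\
C^{-1}\theta(t+r^2)\le D-t\le C\theta(t+r^2),
\end{gathered}
\end{equation}
with $C$ independent of $\theta$. By \eqref{curv},
\begin{equation}\label{DRm}
(D-t)\,|\riem(h(t))|\le C\theta .
\end{equation}
After any rescaling, the same construction and estimates apply with $\min\{r,1\}$ in place of $r$.

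\subsection{Hamilton's Harnack inequality.}
Let $h(t)$ be a Ricci flow and write $S=\ric_h$. Our convention is that $\la R(X,Y)Y,X\ra$ is the sectional curvature for orthonormal $X,Y$. For a symmetric tensor $B$ put $\mathcal R(B)X=B^{ab}R(X,e_a)e_b$, so that $\mathcal R(\mathrm{Id})=S$. We differentiate tensors in time using evolving orthonormal frames, and denote this derivative by $\mathcal D_t$. Then $\mathcal D_tS=\Delta S+2\mathcal R(S)$. For a vector $W$ define the quadratic form
\begin{align*}
\mathcal H_W(X,X)={}&\big(\mathcal D_tS-\tfrac12\nabla^2R_h-S^2\big)(X,X)\\
&+2(\nabla_WS)(X,X)-2(\nabla_XS)(W,X)+\la R(X,W)W,X\ra .
\end{align*}
Suppose that $h(t)$, $t\in(0,T)$, is complete, has non-negative complex sectional curvature, and has bounded curvature for $t$ bounded away from $0$. Brendle's extension \cite{Bre} of Hamilton's inequality \cite{Ham93} states that
\begin{equation}\label{hamilton}
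\mathcal H_W+\frac{S}{2t}\ge0\qquad\text{for all }W .
\end{equation}

Now let $h(t)$ be asymptotically non-negatively curved. As $\lambda\to0$, the flows $\lambda^{-2}h(\lambda^2t)$, with arbitrary base points, subconverge smoothly to flows to which \eqref{hamilton} applies. Hence, on any fixed compact time interval in $(0,\infty)$, the rescaled flows satisfy
\begin{equation}\label{almost}
\sec\ge-\eta_\lambda,\qquad\mathcal H_W+\frac S{2t}\ge-\eta_\lambda(1+|W|^2),\qquad\text{with }\lim_{\lambda\to0}\eta_\lambda=0 .
\end{equation}

\subsection{Harmonic map heat flow.}\label{sub:hmf}
Let $\varphi$ solve the harmonic map heat flow between closed Ricci flows $(M,g(t))$ and $(N,h(t))$. Write
$$P=d\varphi,\quad H=\nabla d\varphi,\quad\tau=\mathrm{tr}\,H=\partial_t\varphi,\quad A=PP^*,\quad k=\mathrm{Id}-A .$$
Indices $i,j$ refer to an orthonormal frame of $M$, and $P_i=P(e_i)$. Tensors on $N$ are evaluated along $\varphi$, and $\Box=\mathcal D_t-\Delta$ on tensors. Let $\dot\Gamma$ be the time derivative of the connection of $h$, so that
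$$\la\dot\Gamma(B),W\ra=B^{ab}\big((\nabla_WS)(e_a,e_b)-2(\nabla_aS)(W,e_b)\big).$$
By the Bianchi identity $\dot\Gamma(\mathrm{Id})=0$, and the same holds on $M$. Commuting derivatives gives
\begin{align}
\mathcal D_tP_i&=\nabla_i\tau+(\ric_g)_{ij}P_j-SP_i,\label{DtP}\\
\Delta P_i&=\nabla_i\tau+(\ric_g)_{ij}P_j-\mathcal R(A)P_i,\nonumber\\
\mathcal D_t\tau&=\Delta\tau+2(\ric_g)_{ij}H_{ij}+\mathcal R(A)\tau-S\tau+\dot\Gamma(A).\nonumber
\end{align}
Therefore
\begin{equation}\label{boxP}
\Box P=-\mathcal R(k)P,\qquad\Box\tau=2(\ric_g)_{ij}H_{ij}-\mathcal R(k)\tau-\dot\Gamma(k),
\end{equation}
and $\Box k=\mathcal R(k)A+A\mathcal R(k)+2H_{ij}\otimes H_{ij}$.

Suppose that $\dim N=n$, $\sec_h\ge-\eta$ and $k\ge0$. On a unit eigenvector of $k$ the last expression is at least $-2n\eta$. By the tensor maximum principle, a bound $k\ge c$ at time $t'$ implies
\begin{equation}\label{lipschitz}
k\ge c-2n\eta(t-t')
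\end{equation}
for as long as the right hand side is positive. During this time $d\varphi$ is bounded, so the solution continues to exist.

We also use the usual Bernstein estimates \cite{CZ06,LT}. If $|d\varphi|\le C$ from time $t'$ on, and both metrics have bounded curvature and curvature derivatives at scale $\sqrt{t-t'}$, then
\begin{equation}\label{bernstein}
|\nabla^jd\varphi|\le C_j(t-t')^{-j/2}.
\end{equation}
The estimate for $j=1$ has a local version: a bound $|H|\le C/\rho$ at time $t'$ on a ball of radius $\rho$ persists on a smaller ball for time $\rho^2$, given bounds for $\riem$ and $\nabla\riem$ at scale $\rho$. These statements hold for a static target as well.

\section{Comparing two Ricci flows}\label{sec:harnack}

We keep the setting of Subsection \ref{sub:hmf}. Let $\Box\chi=\la S,k\ra$ and let $\xi$ be any smooth function. For $W\in\varphi^*TN$ define
\begin{equation}\label{Q}
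Q(W)=R_g-R_h+2\partial_t\chi+\xi+|W|^2-2\la W,\tau\ra-|P^*W-\nabla\chi|^2 .
\end{equation}
Write $-|\tau+Pv|^2=\min_W(|W|^2-2\la W,\tau+Pv\ra)$ and minimise in $v$. This shows that \eqref{harnack} holds for all $v$ if and only if $Q(W)\ge0$ for all $W$. The quadratic part of $Q$ is $k(W,W)$. So if $k>0$, then $q=\min_WQ(W)$ is smooth, and the minimum is attained at
\begin{equation}\label{W0}
W_0=k^{-1}(\tau-P\nabla\chi).
\end{equation}

\begin{lemma}\label{lem:identity}
If $k>0$, then $\Box q\ge2\la k,\mathcal H_{W_0}\ra+\Box\xi$. No curvature assumption is needed.
\end{lemma}

\begin{proof}
Fix a point of space-time. Extend the vector $W_0$ at this point to a local section $W$ such that, at the point,
$$\nabla_iW=SP_i,\qquad\Box W=0 .$$
The function $Q(W)-q$ is non-negative and vanishes at the point, so $\Box q\ge\Box\,Q(W)$ there. Put $\vartheta=P^*W-\nabla\chi$. At the point, \eqref{W0} reads
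\begin{equation}\label{critical}
W=\tau+P\vartheta,
\end{equation}
and $\nabla\vartheta$ is the symmetric tensor $B=\la H,W\ra+P^*SP-\nabla^2\chi$.

We treat the terms of \eqref{Q} in turn. Since $\Box(R_h\circ\varphi)=\partial_tR_h-\la\nabla^2R_h,A\ra$,
\begin{equation}\label{t1}
\Box(R_g-R_h)=2|\ric_g|^2-2|S|^2-\la\nabla^2R_h,k\ra .
\end{equation}
Differentiating the equation for $\chi$ gives $\Box\partial_t\chi=2\la\ric_g,\nabla^2\chi\ra+\partial_t\la S,k\ra$. So by \eqref{DtP},
\begin{equation}\label{t2}
\begin{split}
\Box(2\partial_t\chi)={}&4\la\ric_g,\nabla^2\chi-P^*SP\ra+2\la\mathcal D_tS+\nabla_\tau S,k\ra\\
&-4\la SP_i,\nabla_i\tau\ra+4|SP|^2 .
\end{split}
\end{equation}
By \eqref{boxP},
\begin{equation}\label{t3}
\begin{split}
\Box\big(|W|^2-2\la W,\tau\ra\big)={}&-2|SP|^2+4\la SP_i,\nabla_i\tau\ra-4\big\la\ric_g,\la H,W\ra\big\ra\\
&+2\la\mathcal R(k)\tau,W\ra+2\la\dot\Gamma(k),W\ra .
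\end{split}
\end{equation}
For the last term of \eqref{Q} we have
\begin{align*}
\Box\la P_j,W\ra&=-\la\mathcal R(k)P_j,W\ra-2\la H_{ij},SP_i\ra,\\
\Box\nabla_j\chi=\nabla_j\la S,k\ra&=\la\nabla_{P_j}S,k\ra-2\la H_{ij},SP_i\ra .
\end{align*}
The terms containing $H$ cancel in $\Box\vartheta$, and we get
\begin{equation}\label{t4}
-\Box|\vartheta|^2=2|B|^2+2\la\mathcal R(k)P\vartheta,W\ra+2\la\nabla_{P\vartheta}S,k\ra .
\end{equation}

Now add \eqref{t1}--\eqref{t4}. The terms containing $\nabla\tau$ cancel. Those containing $\ric_g$ combine with $2|B|^2$ to a square. Moreover $-2|S|^2+2|SP|^2=-2\la S^2,k\ra$. Using \eqref{critical} we obtain
\begin{align*}
\Box\,Q(W)={}&2|\ric_g-B|^2+2\big\la\mathcal D_tS-\tfrac12\nabla^2R_h-S^2+\nabla_WS,\,k\big\ra\\
&+2\la\dot\Gamma(k),W\ra+2\la\mathcal R(k)W,W\ra+\Box\xi\\
={}&2|\ric_g-B|^2+2\la k,\mathcal H_W\ra+\Box\xi .\qedhere
\end{align*}
\end{proof}

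\begin{proof}[Proof of Theorem \ref{thm:harnack}]
By \eqref{lipschitz} with $\eta=0$, the inequality $k>0$ is preserved. Lemma \ref{lem:identity} and \eqref{hamilton} give $\Box q\ge2\la k,\mathcal H_{W_0}+S/2t\ra\ge0$. The maximum principle then preserves $q\ge0$.
\end{proof}

We next convert $Q\ge0$ into an upper bound for the volume of $M$. Suppose that $\dim M=\dim N=n$, that $\varphi_t$ is onto, that $k\ge0$ and that $\sec_h\ge-\eta$. Put $J=|\det P|$ and define the \emph{excess measure} on $N$ by
$$\mu=\varphi_*dv_g-dv_h .$$
The area formula gives $\varphi_*(J\,dv_g)\ge dv_h$, so
\begin{equation}\label{excess}
\mu\ge\varphi_*\big((1-J)\,dv_g\big)\ge0 .
\end{equation}

Let $\lambda_a\in[0,1]$ be the singular values of $P$, and let $K_{ab}$ be the sectional curvatures in an eigenframe of $A$. In the operator norm, $\|k\|\le1-J^2\le2(1-J)$. If $\eta=0$, then
$$\la S,k\ra=\sum_{a\ne b}K_{ab}\Big(1-\frac{\lambda_a^2+\lambda_b^2}2\Big)\le\sum_{a\ne b}K_{ab}(1-\lambda_a\lambda_b)\le R_h(1-J).$$
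In general we apply this computation to $K_{ab}+\eta$. Using \eqref{excess} and $\mu\le\varphi_*dv_g$, we find for every function $w\ge0$ on $N$
\begin{equation}\label{Sk}
\int_Mw\,\la S,k\ra\,dv_g\le\int_NR_hw\,d\mu+C_n\eta\int_Mw\,dv_g .
\end{equation}

\begin{lemma}[Volume inequality]\label{lem:volume}
Suppose in addition that $Q\ge0$. Then for every smooth positive time-dependent function $w$ on $N$,
\begin{align*}
\frac d{dt}\int_Nw\,d\mu\le{}&\int_N\Big(\partial_tw+R_hw+C_n|\nabla^2w|+2\frac{|\nabla w|^2}w\Big)d\mu\\
&+\int_M(\xi+C_n\eta)\,w\,dv_g .
\end{align*}
\end{lemma}

\begin{proof}
The inequality $wQ(\nabla w/w)\ge0$ implies
\begin{align*}
-R_gw\le{}&-R_hw+\xi w+2w\la S,k\ra-2\la\nabla w,\tau\ra+w^{-1}k(\nabla w,\nabla w)\\
&+2w\Delta\chi+2\la\nabla w,P\nabla\chi\ra .
\end{align*}
The second line is a divergence on $M$. So is
$$\Delta_g(w\circ\varphi)=\Delta_hw-\la\nabla^2w,k\ra+\la\nabla w,\tau\ra .$$
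Hence
\begin{align*}
\frac d{dt}\int_Mw\,dv_g&=\int_M\big(\partial_tw+\la\nabla w,\tau\ra-R_gw\big)dv_g\\
&\le\int_M\big(\partial_tw+\Delta_hw-R_hw+\xi w\big)dv_g\\
&\quad+\int_M\big(2w\la S,k\ra-\la\nabla^2w,k\ra+w^{-1}k(\nabla w,\nabla w)\big)dv_g .
\end{align*}
Subtract $\frac d{dt}\int_Nw\,dv_h=\int_N(\partial_tw+\Delta_hw-R_hw)\,dv_h$. Then estimate the last line by \eqref{Sk}, \eqref{excess} and $\|k\|\le2(1-J)$.
\end{proof}

\section{Uniqueness of flows from singular spaces}\label{sec:unique}

In this section and the next, $Z$, $g(t)$ and $h(t)$ are as in Theorem \ref{thm:main}, and constants may depend on them. Note that $b\ge0$, by Definition \ref{def:flow}(a). Both $M$ and $N$ contain $\Zr$, so it makes sense to say that a map $M\to N$ is the identity on a subset of $\Zr$.

\begin{lemma}[Closeness at small times]\label{lem:close}
There is $\Lambda$ with the following property. For every $\delta>0$ and all sufficiently small $t_*>0$ there is a diffeomorphism $\Phi:M\to N$, equal to the identity on $\{r\ge\Lambda\sqrt{t_*}\}$, such that
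$$|\Phi_*g(t_*)-h(t_*)|_{h(t_*)}\le\delta,\qquad\dist_Z(\pi_N\circ\Phi,\pi_M)\le\Lambda\sqrt{t_*}.$$
\end{lemma}

\begin{lemma}[Stability]\label{lem:stable}
There are $T_1,\delta_1,C>0$ with the following property. Let $\Phi$ be as in Lemma \ref{lem:close}, with $\delta\le\delta_1$ and $t_*<T_1$. Then the harmonic map heat flow $\Phi_t:(M,g(t))\to(N,h(t))$ with $\Phi_{t_*}=\Phi$ exists on $[t_*,T_1]$, consists of diffeomorphisms, and satisfies
$$|(\Phi_t)_*g(t)-h(t)|^2_{h(t)}\le C\delta .$$
\end{lemma}

We first show that these imply the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the two lemmata along a sequence with $\delta\to0$ and $t_*\to0$. By \eqref{bernstein}, a subsequence of the resulting maps converges smoothly on $M\times(0,T_1]$. The limit is a harmonic map heat flow consisting of isometries $(M,g(t))\to(N,h(t))$. Isometries have zero tension, so the limit is a single diffeomorphism $\Phi$.

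Each $x\in\Zr$ is eventually fixed by the initial maps, and its image moves with speed at most $C(t-t_*)^{-1/2}$. Near $x$ the metrics $h(t)$ converge to $g_Z$. Letting $t\to0$, we see that $\Phi(x)=x$. Since $\Zr$ has full measure in $M$, it is dense, and so $\pi_N\circ\Phi=\pi_M$. For $t\ge T_1$ we use uniqueness from smooth initial data.
\end{proof}

\section{Proofs of Lemmata \ref{lem:close} and \ref{lem:stable}}\label{sec:proofs}

In Subsections \ref{sub:initial}--\ref{sub:conclusion} we rescale $Z$ and both flows by the factor $\lambda^{-1}$, where $\lambda=\sqrt{t_*}$, without changing notation. Thus $t_*$ becomes $1$. We choose small parameters in the order $s$, $t_1$, $\lambda$. Constants $C$ and $c$ are independent of all three. The symbol $o(1)$ denotes a quantity which tends to zero, uniformly in space, as $\lambda\to0$ with $s$ and $t_1$ fixed.

\subsection{The initial map.}\label{sub:initial}

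\begin{lemma}\label{lem:initial}
Let $s,\eps,\eps'\in(0,1)$. If $t_1<s$ is small enough, and then $\lambda$ is small enough, there is a smooth map $\varphi_0:(M,g(t_1))\to(N,h(s))$ of non-zero degree modulo $2$ such that:
\begin{enumerate}
\item $\varphi_0^*h(s)\le(1+\eps/2)\,g(t_1)$.
\item $|\nabla d\varphi_0|\le C\min\{t_1^{-1/2},\,r^{-1}+s^{-1/2}\}$.
\item On $\{r\ge\sqrt s\}$, $\varphi_0$ is injective and $\eps'$-close to the identity in $C^2$.
\item $\dist_Z(\pi_N\circ\varphi_0,\pi_M)\le C\sqrt s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0=t_1^2$, and let $\Psi:M\to N$ be any map, not necessarily continuous, with $\pi_N\circ\Psi=\pi_M$. By \eqref{almost}, $h(t)\le(1+o(1))h(t')$ for $t_0\le t'\le t\le s$. Combine this with Definition \ref{def:flow}(c) for $h(t_0)$ and with \eqref{distortion} for $g(t_0)$. For each fixed $\eta>0$ and small $\lambda$ we obtain
\begin{equation}\label{coarse}
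\dist_{h(s)}(\Psi(x),\Psi(x'))\le(1+\eta)\dist_{g(t_0)}(x,x')+C_\eta\sqrt{t_0}.
\end{equation}

On $\{r\ge\sqrt{t_0}\}$ the map $\Psi$ is the identity. There $h(t)\le Ch(t')$ for all $0\le t'\le t\le s$, where $h(0)=g_Z$. The Hessian of $\Psi:(M,g(t_0))\to(N,h(s))$ is the difference of the two connections. Integrating their time derivatives from $t=0$ and using \eqref{curv}, we find on this set
\begin{equation}\label{Psi}
|d\Psi|\le C,\qquad|\nabla d\Psi|\le C\int_0^s(t+r^2)^{-3/2}dt\le C/r .
\end{equation}

Choose a maximal $\sqrt{t_0}$-separated set $\{x_i\}$ in $(M,g(t_0))$. Since $|\riem|\le C/t_0$, the balls $B(x_i,2\sqrt{t_0})$ have bounded overlap, and carry a partition of unity $\{\zeta_i\}$ with gradients at most $C/\sqrt{t_0}$. Let $\zeta_0$ be a cut-off with the same gradient bound, equal to $0$ on $\{r\le\sqrt{t_0}\}$ and to $1$ on $\{r\ge C\sqrt{t_0}\}$. Define $\Psi_0(x)$ to be the centre of mass in $(N,h(s))$ of
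$$\zeta_0(x)\,\delta_{\Psi(x)}+(1-\zeta_0(x))\sum_i\zeta_i(x)\,\delta_{\Psi(x_i)} .$$
By \eqref{coarse} with $\eta=1$, the support of this measure has diameter at most $C\sqrt{t_0}$, while $h(s)$ has bounded geometry at the much larger scale $\sqrt s$. So $\Psi_0$ is smooth, $|d\Psi_0|\le C$, and $\Psi_0$ is within $C\sqrt{t_0}$ of $\Psi$. It is the identity on $\{r\ge C\sqrt{t_0}\}$, and by \eqref{distortion} it maps the rest of $M$ into $\{r\le C\}$. A point with large $r$ therefore has exactly one preimage, and the degree modulo $2$ is one.

Run the harmonic map heat flow $\Psi_t$ from $(M,g(t))$ into the static target $(N,h(s))$, starting from $\Psi_0$ at time $t_0$, and let $\varphi_0=\Psi_{t_1}$. The Bochner formula gives $\Box|d\Psi_t|^2\le Cs^{-1}|d\Psi_t|^4$, so $|d\Psi_t|\le C$ on $[t_0,t_1]$ if $t_1\le cs$. Now (2) follows from \eqref{bernstein}, its local version, and \eqref{Psi}. Points move by at most $C\sqrt{t_1}$, which gives (4). On $\{r\ge\sqrt s/2\}$ the initial map is the identity and, by \eqref{outer}, the metrics are bounded in $C^2$ independently of $t_1$ and $\lambda$. Schauder estimates then give (3) for small $t_1$.

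It remains to prove (1). Given a unit covector at $\varphi_0(x)$, extend it to the differential of a function $\psi$ on $(N,h(s))$ with $|\nabla\psi|\le1+\eta$ and $|\nabla^2\psi|\le C(s,\eta)$. Then $u=\psi\circ\Psi_t$ satisfies $|\Box u|\le C(s,\eta)$. By \eqref{coarse} and inf-convolution, $u(\cdot,t_0)$ is within $C_\eta\sqrt{t_0}$ of a $(1+\eta)^2$-Lipschitz function.

If $\Box v=0$ along a Ricci flow, then $|\nabla v|^2$ and $2(t-t')|\nabla v|^2+v^2$ are subsolutions of the heat equation. So Lipschitz bounds are preserved, and $|\nabla v(t)|\le(t-t')^{-1/2}\sup|v(t')|$. Duhamel's formula gives
$$|\nabla u|(x,t_1)\le(1+\eta)^2+C_\eta\sqrt{t_0/t_1}+C(s,\eta)\sqrt{t_1}.$$
Choosing first $\eta$ and then $t_1$ small proves (1).
\end{proof}

\subsection{Estimate of the excess volume.}
By \eqref{threshold} we can fix $\beta>1+b$ and $\gamma\in(0,\frac14)$ with
\begin{equation}\label{exponents}
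2\beta+8\gamma<d .
\end{equation}
Put $\eps=s^{2\gamma}$, and take $\varphi_0$ from Lemma \ref{lem:initial}, with $\eps'$ small depending on $s$. For $t\in[0,1]$ write $\sigma=s+t$ and consider the Ricci flows
$$\tilde g(t)=(1+\eps)\,g\Big(t_1+\frac t{1+\eps}\Big),\qquad\tilde h(t)=h(\sigma).$$
Let $\varphi_t$ be the harmonic map heat flow between them starting from $\varphi_0$. The notation of Section \ref{sec:harnack} now refers to this pair.

Initially $k\ge\eps/4$. By \eqref{almost} and \eqref{lipschitz}, for small $\lambda$ the flow exists on $[0,1]$ and satisfies $k\ge\eps/8$. Each $\varphi_t$ is onto, because of its degree. By \eqref{bernstein},
\begin{equation}\label{tau}
|\nabla^jd\varphi|\le C_jt^{-j/2}.
\end{equation}

\begin{lemma}\label{lem:excess}
If $t_1$ and then $\lambda$ are small enough, then for all $y\in N$ and $t\in[0,1]$,
$$\mu_t\big(B_{\tilde h(t)}(y,1)\big)\le Cs^\gamma .$$
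\end{lemma}

\begin{proof}
Write $\hat r=\min\{r,1\}$.

{\bf Step 1: the Harnack inequality.} Solve $\Box\chi=\la S,k\ra$ with $\chi(\cdot,0)=0$. At $t=0$ we have
$$\min_WQ(W)\ge\xi+R_{\tilde g}-R_{\tilde h}-4\eps^{-1}|\tau|^2-o(1).$$
On $\{r\ge\sqrt s\}$, Lemma \ref{lem:initial}(3) and \eqref{outer} for both flows give, at $t=0$,
$$|k|+\hat r^2\,|R_{\tilde g}-R_{\tilde h}|\le C(\eps+s\hat r^{-2}),\qquad|\tau|\le Cs\hat r^{-3}.$$
On this set $s\hat r^{-2}\le(s\hat r^{-2})^{4\gamma}=\eps^2\hat r^{-8\gamma}$. On $\{r\le\sqrt s\}$ we have $|\tau|^2+|R_{\tilde h}|\le Cr^{-2}$ by Lemma \ref{lem:initial}(2), and $\eps^{-1}\le\eps r^{-8\gamma}$. Everywhere $R_{\tilde g}\ge-o(1)$, by \eqref{weak}. Consequently
\begin{equation}\label{k0}
1-J\le C\eps\hat r^{-8\gamma}\ \text{ on }\{r\ge\sqrt s\},\qquad1\le\eps\hat r^{-8\gamma}\ \text{ on }\{r\le\sqrt s\},
\end{equation}
at $t=0$, and we can choose a smooth initial value $\xi_0$ for which $q(\cdot,0)\ge0$ and
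\begin{equation}\label{xi0}
0\le\xi_0\le C\eps\hat r^{-2-8\gamma}.
\end{equation}

On $M\times[0,1]$ the quantities $|\tau|$, $|\nabla\chi|$ and $\|k^{-1}\|$ are bounded in terms of $s$ and $t_1$. For $\tau$ this follows from Lemma \ref{lem:initial}(2) and the Bernstein estimates, and for $\nabla\chi$ from Duhamel's formula as above. So the minimiser \eqref{W0} is bounded independently of $\lambda$. Let $\xi$ solve
$$\Box\xi=\sigma^{-1}\la S,k\ra+\eta',\qquad\xi(\cdot,0)=\xi_0 .$$
By \eqref{almost} and Lemma \ref{lem:identity}, there is a choice of the constant $\eta'=o(1)$ for which $\Box\xi\ge0$ and $\Box q\ge0$. Thus $\xi\ge0$ and $Q\ge0$ on $[0,1]$.

{\bf Step 2: the weights.} Let $\varrho$ solve the heat equation on $(N,\tilde h(t))$ with initial value $\dist_{h(s)}(y,\cdot)$. Then
$$|\nabla\varrho|\le1,\qquad|\nabla^2\varrho|+|\partial_t\varrho|\le Ct^{-1/2}.$$
Let $D$ be the function of Subsection \ref{sub:weight} at time $\sigma$, built from $\hat r$. Define
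$$w=\sigma^{-\gamma}D^{-\beta}e^{-\varrho},\qquad\bar w=\frac{Dw}{\beta-1},\qquad
\mathcal V=\int_Nw\,d\mu,\qquad\mathcal X=\int_M\xi\bar w\,dv_{\tilde g}.$$
By \eqref{threshold} and \eqref{DRm}, for small $\theta$ and $\lambda$,
$$R_{\tilde h}D\le b+o(1)+C\theta\le\beta-1 .$$
Using \eqref{DRm} again,
\begin{equation}\label{w1}
R_{\tilde h}w+\frac{R_{\tilde h}\bar w}\sigma\le\frac\beta{\beta-1}R_{\tilde h}w+\frac{C\theta}\sigma w\le\Big(\frac\beta D+\frac{C\theta}\sigma\Big)w .
\end{equation}
From \eqref{D} we obtain
\begin{equation}\label{w2}
\partial_tw\le\Big(-\frac\gamma\sigma-\frac\beta D+\frac C{\sqrt t}\Big)w,\qquad
\partial_t\bar w+w\le\Big(-\frac\gamma\sigma+\frac C{\sqrt t}\Big)\bar w,
\end{equation}
and, for $f=w$ and $f=\bar w$,
\begin{equation}\label{w3}
\frac{|\nabla f|}f\le C\sqrt{\frac\theta\sigma}+1,\qquad\frac{|\nabla^2f|}f\le C\Big(\frac\theta\sigma+\frac1{\sqrt t}\Big).
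\end{equation}
The constants here do not depend on $\theta$.

{\bf Step 3: the differential inequality.} The derivative of $\mathcal V$ is bounded by Lemma \ref{lem:volume}. For $\mathcal X$, integration by parts gives
$$\mathcal X'=\int_M\bar w\,\Box\xi\,dv_{\tilde g}+\int_M\xi\big(\partial_t\bar w+\la\nabla^2\bar w,A\ra+2\la\nabla\bar w,\tau\ra-R_{\tilde g}\bar w\big)dv_{\tilde g}.$$
We estimate the first integral by \eqref{Sk}. In the second we use $R_{\tilde g}\ge-o(1)$. By \eqref{tau}, \eqref{w3} and $\sqrt\sigma\le\sqrt t+\sqrt s$,
$$|\nabla\bar w||\tau|\le C\Big(\frac{\sqrt\theta}\sigma+a(t)\Big)\bar w,\qquad\text{where }a(t)=\frac1{\sqrt t}+\frac{\sqrt s}{(s+t)\sqrt t}.$$
The errors containing $\eta_\lambda$ and $\eta'$ are at most $o(1)\int_Mw\,dv_{\tilde g}$. This is $o(1)(\mathcal V+1)$, since $\int_Nw\,dv_{\tilde h}\le C(s)$ by \eqref{almost} and volume comparison.

Add the two inequalities and use \eqref{w1}--\eqref{w3}. The terms $\beta/D$ cancel, as do the terms $\int\xi w$. What remains is
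$$(\mathcal V+\mathcal X)'\le\Big(\frac{C\sqrt\theta-\gamma}\sigma+Ca(t)\Big)(\mathcal V+\mathcal X)+o(1).$$
We now fix $\theta$ so small that also $C\sqrt\theta\le\gamma$. Since $\int_0^1a\,dt\le2+\pi$,
\begin{equation}\label{gronwall}
\mathcal V(t)\le C\big(\mathcal V(0)+\mathcal X(0)\big)+o(1).
\end{equation}

{\bf Step 4: the initial values.} Put $E=\exp(-\dist_Z(\pi_N(y),\pi_M(\cdot)))$. At $t=0$ we have $D\circ\varphi_0\ge c\hat r^2$. This follows from Lemma \ref{lem:initial}(3) where $r\ge\sqrt s$, and from $D\ge s$ elsewhere. By \eqref{distortion} and Lemma \ref{lem:initial}(4), $e^{-\varrho}\circ\varphi_0\le CE$. Hence
$$w\circ\varphi_0\le Cs^{-\gamma}\hat r^{-2\beta}E,\qquad\bar w\circ\varphi_0\le Cs^{-\gamma}\hat r^{2-2\beta}E .$$
Since $\varphi_0$ is injective on $\{r\ge\sqrt s\}$,
$$\mathcal V(0)\le\int_{\{r\ge\sqrt s\}}(1-J)\,w\,dv_{\tilde g}+\int_{\{r<\sqrt s\}}w\,dv_{\tilde g}.$$
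Now \eqref{k0}, \eqref{xi0} and \eqref{volume} yield
$$\mathcal V(0)+\mathcal X(0)\le C\eps s^{-\gamma}\int_Z\hat r^{-2\beta-8\gamma}\,e^{-\dist_Z(\pi_N(y),\cdot)}\,dv_Z\le Cs^\gamma .$$
The last integral is bounded by \eqref{integrals} and \eqref{exponents}. By \eqref{gronwall}, $\mathcal V(t)\le Cs^\gamma$ for small $\lambda$. On $B_{\tilde h(t)}(y,1)$ we have $\sigma,D,\varrho\le C$, so $w\ge c$ there. This proves the lemma.
\end{proof}

\subsection{From volume to the metric.}\label{sub:conclusion}

\begin{proof}[Proof of Lemma \ref{lem:close}]
We let $s\to0$, always taking $t_1$ and $\lambda$ so small that Lemma \ref{lem:excess} holds. The estimates below are uniform in these choices.

Fix $t\in(0,1]$ and suppose that $\|k(x,t)\|\le\frac14$. By \eqref{tau}, $\|k\|\le\frac12$ on $B(x,c\sqrt t)$. By lifting geodesics, $\varphi_t(B(x,\rho))$ contains $B(\varphi_t(x),\rho/2)$ for $\rho\le c\sqrt t$. Since $\varphi_t$ is $1$-Lipschitz and $h$ is non-collapsed, $\vol B(x,\rho)\ge c\rho^n$. Take $\rho=c\|k(x,t)\|\sqrt t$, so that $\|k\|\ge\frac12\|k(x,t)\|$ on $B(x,\rho)$. Then \eqref{excess} and Lemma \ref{lem:excess} give
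\begin{equation}\label{ksmall}
\|k(x,t)\|^{n+1}\,t^{n/2}\le Cs^\gamma .
\end{equation}

As $M$ is connected, for small $s$ either \eqref{ksmall} holds at every $x$, or $\|k\|>\frac14$ everywhere. In the second case $1-J\ge\frac18$, so $\mu_t\ge\frac18dv_{\tilde h}$, contrary to Lemma \ref{lem:excess}. Thus $\sup_M\|k(\cdot,t)\|\to0$, and $\varphi_t$ is a covering. It has only one sheet, since otherwise $\mu_t\ge dv_{\tilde h}$.

Interpolation with \eqref{tau} gives $\nabla(\varphi_t^*\tilde h(t))\to0$, and hence $H(\cdot,t)\to0$, uniformly on $M$. By \eqref{tau} and dominated convergence,
$$\int_0^1\sup_M|\tau|\,dt\to0 .$$
Together with Lemma \ref{lem:initial}(3), this shows that $\varphi_1$ tends uniformly to the identity on $\{r\ge\frac12\}$. Both maps have bounded Hessian there, so the convergence is in $C^1$ on $\{r\ge1\}$.

Interpolate between $\varphi_1$ and the identity on $\{1\le r\le\Lambda\}$, with $\Lambda$ fixed. We obtain a map $\Phi$ which is the identity on $\{r\ge\Lambda\}$ and is $C^1$-close to $\varphi_1$. It is a local diffeomorphism homotopic to $\varphi_1$, and hence a diffeomorphism. The metrics $\tilde g(1)$ and $\tilde h(1)$ differ from $g(1)$ and $h(1)$ by $O(\eps+s)$. So $|\Phi_*g(1)-h(1)|\le\delta$ once $s$ is small.

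Finally, $\tilde h(1)\le2\tilde h(t)$ on $[0,1]$ by \eqref{almost}, so $\Phi$ is at bounded $\tilde h(1)$-distance from $\varphi_0$. Lemma \ref{lem:initial}(4) and \eqref{distortion} give $\dist_Z(\pi_N\circ\Phi,\pi_M)\le C$. We enlarge $\Lambda$ accordingly and undo the rescaling.
\end{proof}

\subsection{The stability estimate.}
We return to the original scale. The following is an energy argument for the Ricci--DeTurck flow; compare \cite{DL,DSS}.

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Put $\hat g=(\Phi_t)_*g(t)$ and $u=\hat g-h$. All norms refer to $h(t)$. Let $\delta_0$ be a small constant, and consider the maximal interval in $[t_*,T_1]$ on which $\Phi_t$ is a diffeomorphism and $|u|\le\delta_0$. It suffices to prove $|u|^2\le C\delta$ on this interval. Indeed, for small $\delta$ the interval is then all of $[t_*,T_1]$.

The metric $\hat g$ solves the Ricci--DeTurck flow with background $h$. The standard expansion of this equation (see \cite[Section 4.2]{GS}) gives, for small $\delta_0$,
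\begin{equation}\label{deturck}
\partial_t|u|^2-\nabla_a\big(\hat g^{ab}\nabla_b|u|^2\big)\le-|\nabla u|^2+4\la\mathcal R(u),u\ra+C\delta_0|\riem||u|^2 .
\end{equation}
In an eigenframe of $u$ we have $\la\mathcal R(u),u\ra=\sum_{a\neq b}K_{ab}u_au_b$. If all $K_{ab}\ge0$, this is at most $\sum_aS_{aa}u_a^2\le\frac12R_h|u|^2$. By Definition \ref{def:flow}(a), \eqref{threshold} and \eqref{DRm}, it follows that
\begin{equation}\label{reaction}
D\big(4\la\mathcal R(u),u\ra-R_h|u|^2+C\delta_0|\riem||u|^2\big)\le\big(b+\tfrac14\big)|u|^2,
\end{equation}
provided $T_1$, $\theta$ and $\delta_0$ are small. Here $D$ is built from $r$.

Fix a point $(y,\bar t)$ in the interval under consideration. Put $\ell^2=\bar t+r(y)^2$ and $\alpha=(d-1)/2$, so that $\alpha>b+\frac12$. Let
$$\omega=D^{-\alpha}\exp\Big(-\frac{\dist_{h(t)}(y,\cdot)+C\sqrt t}\ell\Big),\qquad\mathcal E(t)=\int_N|u|^2\omega\,dv_h,$$
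with the constant of \eqref{distortion}. The weight $\omega$ is Lipschitz, and almost everywhere
$$\partial_t\omega\le-\frac\alpha D\,\omega,\qquad\frac{|\nabla\omega|^2}\omega\le C\Big(\frac\theta D+\frac1{\ell^2}\Big)\omega .$$
Multiply \eqref{deturck} by $\omega$ and integrate by parts. Absorbing the cross term into $|\nabla u|^2\omega$ and using \eqref{reaction}, we find for small $\theta$
$$\mathcal E'\le\int_N\Big(\frac{b+\frac14+C\theta-\alpha}D+\frac C{\ell^2}\Big)|u|^2\omega\,dv_h\le\frac C{\ell^2}\,\mathcal E .$$
Hence $\mathcal E(t)\le C\mathcal E(t_*)$ for $t\le\bar t$.

At time $t_*$ we have $|u|\le\delta$. Where $\Phi$ is the identity we also have $|u|\le Ct_*/r^2$, by \eqref{outer}. So $|u|^2\le C\delta t_*/(t_*+r^2)$. Pull the integral back to $M$ by $\Phi$, and use \eqref{distortion}, \eqref{volume} and \eqref{integrals}. This gives
$$\mathcal E(t_*)\le C\delta t_*\int_Z(t_*+r^2)^{-\frac{d+1}2}e^{-\dist_Z(\pi_N(y),\cdot)/\ell}\,dv_Z\le C\delta\,\ell^{n-d}\sqrt{t_*}.$$

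Consider the backward parabolic cylinder of radius $c\ell$ at $(y,\bar t)$, cut off at time $t_*$. On it $h$ has bounded geometry at scale $\ell$, by \eqref{curv}, Definition \ref{def:space}(1) and Definition \ref{def:flow}(b). Also $\omega\ge c\ell^{1-d}$ there. By \eqref{deturck}, the function $(e^{-Ct/\ell^2}|u|^2-\delta^2)_+$ is a subsolution of a uniformly parabolic equation in divergence form on this cylinder, and it vanishes at time $t_*$. Moser's mean value inequality gives
$$|u|^2(y,\bar t)\le C\delta^2+C\ell^{d-1-n}\sup_{t\le\bar t}\mathcal E(t)\le C\delta^2+C\delta\frac{\sqrt{t_*}}\ell\le C\delta .\qedhere$$
\end{proof}

\section{Conical singularities and Corollary \ref{cor}}\label{sec:cones}

Let $(E,g_E,f)$ be an asymptotically conical gradient expander with non-negative curvature operator. We normalise it so that
$$\nabla^2f=\ric+\tfrac12g_E,\qquad f=|\nabla f|^2+R+\tfrac n2 .$$
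The function $f$ is strictly convex, and $\la\nabla R,\nabla f\ra=-2\ric(\nabla f,\nabla f)\le0$. So $R$ is largest at the minimum point of $f$, and
\begin{equation}\label{maxR}
\max_ER=\min_Ef-\tfrac n2 .
\end{equation}
We estimate this number in two situations.

\begin{lemma}\label{lem:link}
Suppose that the link $X$ of the asymptotic cone admits a Lipschitz map $u$ of non-zero degree to the unit sphere $\mathbb S^{n-1}$. Then
$$\max_ER\le\tfrac12\big(\sup|du|^2-(n-1)\big),$$
where $|du|$ is the Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
Let $g_E(t)=t\phi_t^*g_E$ be the self-similar flow, with $g_E(1)=g_E$. The function $v=tf\circ\phi_t$ solves the heat equation along it. Fix $\eta>0$ and put $e=1+\sup|du|^2+\eta$. On the end of $E$ use the radial coordinate $\rho=2\sqrt f$, and define $y_1=(\rho-K)_+\,u:E\to\R^n$. For large $K$ we have $|dy_1|^2\le e$.

Let $y_t$, $t\ge1$, be the solution of the heat equation with this initial value. Then $|dy_t|^2\le e$, and each $y_t$ is at bounded distance from $y_1$. So $y_t$ is proper and has non-zero degree, and therefore has a zero. The function
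$$(1+\eta)\big(|y_t|^2+2et\big)+C-4v$$
is a supersolution of the heat equation with quadratic growth. It is non-negative at $t=1$ if $C=C(\eta,K)$ is large, and hence at all later times. At a zero of $y_t$ this gives $4t\min f\le2(1+\eta)et+C$. Let $t\to\infty$, then $\eta\to0$, and use \eqref{maxR}.
\end{proof}

The shrinker of \cite{FIK} on the blow-up of $\mathbb C^m$, $m\geq2$, is asymptotic to the cone with K\"ahler form a multiple of $\sqrt{-1}\,\partial\bar\partial|z|^{2/\nu}$, for a certain $\nu>1$. The K\"ahler expander asymptotic to this cone is the $U(m)$-invariant soliton of Cao \cite{Cao} on $\mathbb C^m$. It has non-negative curvature operator, by Chen--Zhu \cite{CZ02}.

\begin{lemma}\label{lem:FIK}
For every $m\ge2$, this expander satisfies $\max R<m-1$.
\end{lemma}

\begin{proof}
The field $\nabla f$ is a constant multiple of $|z|\partial_{|z|}$. It is asymptotic to $\frac12\rho\,\partial_\rho$, where the cone radius $\rho$ is proportional to $|z|^{1/\nu}$. Hence $\nabla f=\frac\nu2|z|\partial_{|z|}$. At the origin $\nabla^2f=\frac\nu2g_E$, so $\max R=m(\nu-1)$.

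The number $\nu$ is determined in \cite{FIK} by the requirement that the momentum profile of the shrinker, which solves
$$F'+\Big(\frac{m-1}x-\nu\Big)F=m-x,\qquad F(m-1)=0,$$
has no exponentially growing term. Equivalently,
$$\int_{m-1}^\infty(m-x)\,x^{m-1}e^{-\nu x}\,dx=0 .$$
Let $\mathbb E$ denote the mean with respect to the probability measure on $[m-1,\infty)$ proportional to $x^{m-1}e^{-\nu x}dx$. Thus $\mathbb E[x]=m$. Integrating the derivative of $(x-m+1)x^{m-1}e^{-\nu x}$ gives
$$\nu=m-(m-1)^2\,\mathbb E[1/x].$$
By Jensen's inequality $\mathbb E[1/x]>1/m$. So $\nu<2-\frac1m$, which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A space with isolated conical singularities satisfies Definition \ref{def:space} with $d=n$. The flows of \cite{GS} and \cite{CHL} come out of $Z$. Both constructions show that, for every $\Lambda$, the part of $\{r\le\Lambda\sqrt t\}$ at each singular point has diameter $O(\sqrt t)$, and that after rescaling it converges smoothly to a bounded piece of the corresponding expander. Outside these sets $t|\riem|\le C\Lambda^{-2}$ and $|h(t)-g_Z|\le C\Lambda^{-2}$, by \eqref{curv} and \eqref{outer}.

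The expanders have non-negative curvature operator, so Definition \ref{def:flow}(a) and (b) follow. For (c), take a minimising curve in $Z$ and shortcut it between its first entry into and its last exit from each of these finitely many sets. We also see that $b$ is the largest value of the scalar curvature on the expanders. It remains to check that $b<(n-2)/2$.

In case (2) this is Lemma \ref{lem:FIK}. In case (1), let $\kappa<2-\frac1{n-1}$ bound the sectional curvature of a link $X$. By Klingenberg's estimate, $X$ has injectivity radius at least $\pi/\sqrt\kappa$. Map a ball of this radius to the round sphere of curvature $\kappa$ by normal coordinates, and send its complement to the antipode. By Rauch's theorem this map is $1$-Lipschitz, and it has degree one. Lemma \ref{lem:link} gives
$$\max R\le\tfrac12(n-1)(\kappa-1)<\tfrac12(n-2).$$
Theorem \ref{thm:main} now applies in both cases.

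Finally, $Z\times Y$ has singularities of codimension $n$. The product of $h(t)$ with the flow of $Y$ comes out of $Z\times Y$, is asymptotically non-negatively curved, and has the same value of $b$. So Theorem \ref{thm:main} applies to it as well.
\end{proof}

\end{document}
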